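\documentclass[11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Area}{Area}

\begin{document}

\title[Maximal multiplicities on every closed surface]
{A quasimode approach to maximal eigenvalue multiplicities on every closed surface}
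\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemannian surface, the multiplicity of the $k$-th Laplace eigenvalue is
$\mathrm O(\sqrt k)$, and normalized eigenfunctions are bounded by $\mathrm O(k^{1/4})$. Both orders
are attained on the round sphere. Sogge and Zelditch proved that a real analytic surface which attains
either of them is a sphere or a projective plane. We show that no such restriction exists for smooth
metrics. Every conformal class on every closed surface contains a smooth metric for which the $k$-th
eigenvalue has multiplicity at least $(2-\eps)\sqrt k$ for infinitely many~$k$, where $2$ is the
constant of the round sphere. These metrics have maximal eigenfunction growth. The proof turns
spherical harmonics into exact eigenfunctions by conformal perturbations supported in discs which are
so small that most great circles miss them.
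\end{abstract}

\maketitle

\section{Introduction and Motivation}\label{sec:intro}

The eigenvalues of the Laplacian on a closed surface are simple for a generic metric~\cite{Uhl}. At the
other extreme, the eigenspaces of the round sphere are as large as the remainder in Weyl's law permits,
and they contain eigenfunctions which are as large in the supremum norm as eigenfunctions can be. The
problem of \emph{maximal eigenfunction growth}, posed by Sogge and Zelditch~\cite{SZ}, is to determine
the manifolds which share this last property. The same question can be asked for the stronger property
of \emph{maximal multiplicity growth}. For real analytic metrics, both properties restrict the
topology. In this work we settle the topological and conformal parts of both questions for smooth
surfaces: every closed surface and every conformal class occurs.

\subsection{Mathematical framework}
Let $(M,g)$ be a closed connected surface, orientable or not, with a $C^\infty$ metric. All functions
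are real valued. We denote by
\[
0=\lambda_0<\lambda_1\leq\lambda_2\leq\dots
\]
the eigenvalues of $-\Delta_g$, and by $m_g(\lambda)$ the multiplicity of~$\lambda$. Weyl's law reads
\begin{equation}\label{eq:weyl}
k\sim\frac{\Area(M,g)}{4\pi}\,\lambda_k,\qquad k\to\infty .
\end{equation}
If $(u_a)$ is an orthonormal basis of the eigenspace of an eigenvalue $\lambda>0$, the local Weyl law
with remainder~\cite{Hor} gives
\begin{equation}\label{eq:hormander}
\forall x\in M,\qquad E_\lambda(x):=\sum_a u_a(x)^2\leq C_g\sqrt\lambda .
\end{equation}
Hence $m_g(\lambda_k)=\mathrm O(\sqrt k)$, and $\|u\|_{\infty}=\mathrm O(\lambda^{1/4})$ for
$L^2$-normalized eigenfunctions. We say that $g$ has \emph{maximal multiplicity growth} if the scale
invariant quantity
\[
\mathfrak m(g)=\limsup_{k\to\infty}\frac{m_g(\lambda_k)}{\sqrt k}
\]
is positive. We say that $g$ has \emph{maximal eigenfunction growth} if $\lambda^{-1/4}\|u\|_\infty$ is
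bounded away from zero along a sequence of normalized eigenfunctions with $\lambda\to\infty$. The first
property implies the second, since the integral of $E_\lambda$ is $m_g(\lambda)$, and $E_\lambda(x)$ is
the largest value of $u(x)^2$ among normalized elements of the eigenspace.

There are two model surfaces, the unit sphere $\Sph$ and its quotient $\RP$. The letter $S$ stands for
either of them. In order to treat them together, \emph{the degree $\ell$ is always a positive even
integer}. We denote by $\cH_\ell\subset L^2(S)$ the space of spherical harmonics of degree~$\ell$. It
has dimension $2\ell+1$ and is the eigenspace of the eigenvalue $\ell(\ell+1)$. By~\eqref{eq:weyl},
$\mathfrak m$ equals $2$ for $\Sph$ and $2\sqrt2$ for~$\RP$.

\subsection{Main results}
The first result shows that these constants can be approached whatever the topology.

\begin{theo}\label{th:main}
Let $M$ be a closed connected surface and let $\eps\in(0,1)$. Then,
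\begin{enumerate}
\item[(i)] every conformal class on $M$ contains a $C^\infty$ metric $g$ with
$\mathfrak m(g)\geq 2-\eps$;
\item[(ii)] if $M$ is not orientable, it carries a $C^\infty$ metric $g$ with
$\mathfrak m(g)\geq 2\sqrt2-\eps$.
\end{enumerate}
\end{theo}

The order $\sqrt k$ is optimal by~\eqref{eq:hormander}. The second result concerns the eigenfunctions.

\begin{cor}\label{cor:sup}
Every conformal class on every closed connected surface contains a $C^\infty$ metric with maximal
eigenfunction growth. More precisely, let $g$ be as in item~{\rm(i)} of Theorem~\ref{th:main}, scaled
to have area $4\pi$. Then there are normalized eigenfunctions $u_n$, with eigenvalues $\mu_n\to\infty$,
such that
\begin{equation}\label{eq:sup}
\liminf_{n\to\infty}\mu_n^{-1/4}\|u_n\|_\infty\geq\Big(\frac{2-\eps}{4\pi}\Big)^{1/2}.
\end{equation}
Moreover, $\limsup_{n\to\infty} \mu_n^{-1/2}E_{\mu_n}(x)>0$ for all $x$ in a set of positive area.
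\end{cor}

For $\eps=0$, the right-hand side of~\eqref{eq:sup} is the value given by the zonal harmonics
of~$\Sph$. Both results follow from a perturbation theorem for surfaces which contain most of a model
surface.

\begin{defi}\label{def:round}
A \emph{union of discs} is a set $K\subset S$ given as a finite union of closed geodesic discs with
positive radii. We denote by $r(K)$ the sum of these radii. For $\rho\in(0,1/3)$, the surface $(M,g)$
is \emph{$\rho$-round} if there are a union of discs $K$ with $r(K)<\rho$ and a Riemannian isometry
from $S\setminus K$ onto an open subset of~$M$.
\end{defi}

We then regard $S\setminus K$ as a subset of both $S$ and~$M$. A function with compact support in
$S\setminus K$ is extended by zero to both surfaces. Nothing is assumed about the rest of~$M$.

\begin{theo}\label{th:perturb}
Let $(M,g)$ be $\rho$-round. Every neighborhood of the constant $1$ in $C^\infty(M)$ contains a
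positive function $w$ with the following property. There are integers $\ell_n\to\infty$ and
eigenvalues $\mu_n$ of the metric $wg$ such that
\[
\mu_n-\ell_n(\ell_n+1)\xrightarrow[n\to\infty]{}0,\qquad m_{wg}(\mu_n)\geq(1-3\rho)(2\ell_n+1).
\]
\end{theo}

\subsubsection*{Heuristic construction of the metric.}
This paragraph and the next one only describe the strategy, and are not used in the proofs. A
proportion $1-\mathrm O(\rho)$ of the space $\cH_\ell$ is exponentially small on~$K$. These harmonics
are quasimodes on~$M$, so that $M$ has about $2\ell$ eigenvalues exponentially close to $\ell(\ell+1)$.
We want to make them equal.

Multiplying the metric by $1+h$ moves these eigenvalues, to first order, according to the quadratic
form $Y\mapsto\int hY^2$. In dimension two, every quadratic form on $\cH_\ell$ is obtained in this way,
with good control of~$h$. An exponentially small $h$ should therefore be enough to remove the splitting.

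The difficulty is to do this infinitely many times. However small it is, a fixed perturbation splits
the clusters of much higher degree by an amount which later corrections cannot be expected to undo. We
therefore replace $h$, by means of a quadrature formula, with a sum of $\mathrm O(\ell^2)$ bumps of
radius~$\ell^{-3}$. This costs a power of $\ell$ in each $C^m$ norm, which is harmless. The radii add
up to $\mathrm O(1/\ell)$, so the new surface is still $\rho$-round and the construction can be
repeated.

\subsubsection*{Control of the other eigenvalues.}
The part of $M$ which is not round may have its own eigenvalues very close to $\ell(\ell+1)$. We move
them away by increasing the metric on this part, and by choosing the size of the increase through an
averaging argument. This deformation has to be monotone, and it must not split the multiple eigenvalues
created at earlier steps. A dilation has both properties, but it changes the radius of the round part.
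A second quadrature formula, with positive weights, provides a deformation which acts on the earlier
eigenvalues exactly as a dilation does, and which leaves most of the round part untouched.

\subsection{Bibliographic comments and perspectives}\label{sec:biblio}
Maximal multiplicity growth requires a set of periodic geodesics of positive measure, because the
remainder in Weyl's law is otherwise $\mathrm o(\sqrt\lambda)$~\cite{DG}. On surfaces without conjugate
points, the bound~\eqref{eq:hormander} improves by a logarithmic factor~\cite{Ber}.

The closest earlier work is that of Sogge and Zelditch~\cite{SZ}. They prove that maximal eigenfunction
growth requires a point at which the geodesic loops have positive measure. They deduce that, for a real
analytic metric, it can only occur on the sphere or the projective plane. In particular, ``$C^\infty$''
cannot be replaced by ``real analytic'' in Theorem~\ref{th:main} or in Corollary~\ref{cor:sup}. They
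also consider smooth tori of revolution which contain a band of the round sphere. These tori satisfy
the loop condition, and are used in~\cite{SZ} to show that this condition does \emph{not} imply maximal
growth. The idea of placing a round region inside a surface of another topology is taken from that
example. Quasimodes of maximal growth are studied in~\cite{STZ}, and eigenfunctions of size
$\lambda^{1/8}$ on generic surfaces with a circle action are obtained in~\cite{Don}. To our knowledge,
neither kind of maximal growth has been exhibited in the literature on a closed surface other than the
sphere and the projective plane.

A different line of work fixes the index $k$ and lets the metric vary. Upper bounds in terms of $k$ and
of the topology are due to Cheng, Besson and Nadirashvili~\cite{Che,Bes,Nad}; see~\cite{LM} for recent
bounds, and~\cite{CdV87,FGPP} for constructions. These constructions concern finitely many eigenvalues,
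whereas Theorem~\ref{th:main} imposes infinitely many exact coincidences on a single metric.

Several classical tools enter the proof. The stability condition of Section~\ref{sec:stable} is the
transversality hypothesis of Arnold~\cite{Arn} and Colin de Verdi\`ere~\cite{CdV88}, and
Lemma~\ref{lem:products} is a quantitative form of the known fact that it holds on the round
sphere, see~\cite{CdV88}. The averaging argument of Lemma~\ref{lem:wegner} goes back to
Wegner~\cite{Weg}. The convexity argument which produces positive quadrature weights is that of
Tchakaloff~\cite{Tch}. Inflating a small disc into a sphere within a conformal class is standard, see
for instance~\cite{CE}.

Let us finally state what we do not prove. The sequence $(\ell_n)$ is very sparse, and we give no bound
on its growth. Our results therefore do not answer Yau's question, studied in~\cite{Zel}, of whether a
metric on $\Sph$ having \emph{all} the multiplicities of the round metric is round. We do not know
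whether the constants $2$ and $2\sqrt2$ can be exceeded. The method is also specific to surfaces: on
$\mathbb S^n$, the quadratic forms on $\cH_\ell$ form a space of dimension of order $\ell^{2n-2}$, and
those of the type $\int hY^2$ a subspace of dimension of order~$\ell^n$.

\subsection{Outline of the paper}
Section~\ref{sec:model} contains the facts about spherical harmonics that we need. In
Section~\ref{sec:step}, we create one eigenvalue of large multiplicity while preserving those already
constructed. This step is iterated in Section~\ref{sec:final}, where the main results are proved.

\section{Spectral analysis on the model surface}\label{sec:model}

We construct in Section~\ref{sec:avoid} the harmonics which will serve as quasimodes. In
Section~\ref{sec:forms}, we represent any quadratic form on $\cH_\ell$ by a function with very small
support. For a finite-dimensional Euclidean space $V$, we denote by $\Sym(V)$ the space of symmetric
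operators on~$V$. Norms without a subscript are $L^2$ norms or operator norms, and
$\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm. The Legendre polynomial of degree $\ell$ is
denoted by~$P_\ell$.

\subsection{Harmonics which avoid a union of discs}\label{sec:avoid}

\begin{lem}\label{lem:avoid}
Let $K\subset S$ be a union of discs with $r(K)<\rho<1/3$. There is $c>0$ such that, for all large
$\ell$, there is a subspace $\cY_\ell\subset\cH_\ell$ satisfying
\[
\dim\cY_\ell\geq(1-3\rho)(2\ell+1),\qquad
\forall Y\in\cY_\ell,\quad \sup_K|Y|\leq \mathrm e^{-c\ell}\|Y\|.
\]
\end{lem}

\begin{proof}
Consider one disc of radius $r$, lifted to $\Sph$ if $S=\RP$, and polar coordinates $(\theta,\varphi)$
about its center. The complexification of $\cH_\ell$ has the basis, orthonormal in $L^2(\Sph)$,
\[
Y_{\pm j}=\Big(\frac{2\ell+1}{4\pi}\,\frac{(\ell-j)!}{(\ell+j)!}\Big)^{1/2}
(\sin\theta)^j\,P_\ell^{(j)}(\cos\theta)\,\mathrm e^{\pm\mathrm ij\varphi},\qquad 0\leq j\leq\ell .
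\]
On $[-1,1]$, the $j$-th derivative of $P_\ell$ satisfies
$|P_\ell^{(j)}|\leq P^{(j)}_\ell(1)=\frac{(\ell+j)!}{2^jj!\,(\ell-j)!}$. In addition,
\[
\frac{(\ell+j)!}{(\ell-j)!}=\prod_{i=1}^j(\ell+i)(\ell+1-i)\leq\Big(\ell+\frac12\Big)^{2j}.
\]
Let $j_0=\lceil 3r(\ell+\frac12)\rceil$. Since $j!\geq(j/\mathrm e)^j$, we obtain for $\theta\leq r$ and
$j\geq j_0$
\[
|Y_{\pm j}|\leq\Big(\frac{2\ell+1}{4\pi}\Big)^{1/2}
\Big(\frac{\mathrm e\,r(\ell+\frac12)}{2j}\Big)^j\leq\Big(\frac{2\ell+1}{4\pi}\Big)^{1/2}2^{-j}.
\]
By the Cauchy--Schwarz inequality, a harmonic $Y$ orthogonal to all $Y_j$ with $|j|<j_0$ is bounded on
the disc by $C\ell^{1/2}2^{-3r\ell}\|Y\|$. For real $Y$, this orthogonality amounts to at most
$2j_0-1\leq3r(2\ell+1)+1$ real linear conditions.

Let $\cY_\ell$ be the subspace defined by these conditions for all the discs of~$K$. Its codimension is
at most $3r(K)(2\ell+1)$ plus the number of discs. This is less than $3\rho(2\ell+1)$ for large~$\ell$.
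\end{proof}

\subsection{Representation of quadratic forms}\label{sec:forms}
For a continuous function $h$ on $S$, define $T_\ell h\in\Sym(\cH_\ell)$ by
\[
\langle (T_\ell h)Y,Y'\rangle=\int_S hYY'.
\]

\begin{lem}\label{lem:products}
Let $S=\Sph$, and let $\mathcal P_\ell$ be the span of the spherical harmonics of degrees
$0,2,\dots,2\ell$. Then $T_\ell$ is a bijection from $\mathcal P_\ell$ onto $\Sym(\cH_\ell)$, and
\[
\forall h\in\mathcal P_\ell,\qquad \|h\|^2\leq16\pi\,\|T_\ell h\|_{\mathrm{HS}}^2 .
\]
\end{lem}

\begin{proof}
The orthogonal projection on $\cH_\ell$ has kernel $\frac{2\ell+1}{4\pi}P_\ell(x\cdot y)$, so that
\[
\|T_\ell h\|_{\mathrm{HS}}^2=\Big(\frac{2\ell+1}{4\pi}\Big)^2\iint h(x)h(y)P_\ell(x\cdot y)^2\dd x\dd y .
\]
Write $h=\sum_{n=0}^\ell h_{2n}$, where $h_{2n}$ is a harmonic of degree $2n$. The Funk--Hecke formula
gives
\[
\|T_\ell h\|_{\mathrm{HS}}^2=\frac{(2\ell+1)^2}{8\pi}\sum_{n=0}^\ell\|h_{2n}\|^2\int_{-1}^1P_\ell^2P_{2n}.
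\]
Set $\gamma_n=4^{-n}\binom{2n}{n}$. Adams' formula~\cite{Ada} for the integral of three Legendre
polynomials states that, for $0\leq n\leq\ell$,
\[
\int_{-1}^1P_\ell^2P_{2n}=\frac{2}{2\ell+2n+1}\,\frac{\gamma_n^2\,\gamma_{\ell-n}}{\gamma_{\ell+n}} .
\]
Since $\gamma_{n+1}/\gamma_n=(2n+1)/(2n+2)$, the sequence $(\gamma_n)$ decreases and the sequence
$(n\gamma_n^2)$ increases. Thus $\gamma_{\ell-n}\geq\gamma_{\ell+n}$ and
$\gamma_n^2\geq\gamma_\ell^2\geq1/(4\ell)$. The integral is therefore at least
\[
\frac1{2\ell(4\ell+1)}\geq\frac1{2(2\ell+1)^2},
\]
which proves the inequality. In particular $T_\ell$ is injective on $\mathcal P_\ell$. It is onto
because $\dim\mathcal P_\ell=\sum_{n=0}^\ell(4n+1)=(\ell+1)(2\ell+1)=\dim\Sym(\cH_\ell)$.
\end{proof}

The next lemma, which holds for both model surfaces, reduces the support of~$h$.

\begin{lem}\label{lem:bumps}
For all large $\ell$, there are a union of discs $K_\ell\subset S$ with $r(K_\ell)\leq C/\ell$, and a
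linear map $A\mapsto h_A$ from $\Sym(\cH_\ell)$ to $C^\infty(S)$, such that
\[
T_\ell h_A=A,\qquad\supp h_A\subset K_\ell,\qquad
\forall m\geq0,\quad\|h_A\|_{C^m}\leq C_m\,\ell^{7+3m}\|A\| .
\]
The constants $C$ and $C_m$ do not depend on $\ell$.
\end{lem}

\begin{proof}
Assume first that $S=\Sph$. Take the product of the Gauss rule with $2\ell+1$ nodes in $\cos\theta$ and
of the rule with $4\ell+1$ equally spaced nodes in~$\varphi$. This quadrature formula has
$\mathrm O(\ell^2)$ nodes $x_\nu$ and positive weights $a_\nu$, and it is exact for polynomials of
degree at most~$4\ell$.

Given $A$, let $p\in\mathcal P_\ell$ be the solution of $T_\ell p=A$. Exactness applied to $pYY'$ gives
\[
\langle AY,Y'\rangle=\sum_\nu a_\nu p(x_\nu)Y(x_\nu)Y'(x_\nu).
\]
Exactness applied to $1$ and to $p^2$, together with Lemma~\ref{lem:products}, gives
\begin{equation}\label{eq:mass}
\sum_\nu a_\nu|p(x_\nu)|\leq\sqrt{4\pi}\,\|p\|\leq8\pi\|A\|_{\mathrm{HS}}\leq C\ell^{1/2}\|A\| .
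\end{equation}
Let $K_\ell$ be the union of the discs of radius $s=\ell^{-3}$ centered at the nodes. In the disc
centered at $x_\nu$, choose a smooth function $\beta_\nu\geq0$ with integral $1$ and
$\|\beta_\nu\|_{C^m}\leq C_ms^{-2-m}$. Set
\[
\widetilde h_A=\sum_\nu a_\nu p(x_\nu)\beta_\nu .
\]
By~\eqref{eq:mass}, $\|\widetilde h_A\|_{C^m}\leq C_m\ell^{7+3m}\|A\|$.

For a normalized $Y\in\cH_\ell$, the addition theorem gives $\|Y\|_\infty\leq C\ell^{1/2}$ and
$\|\nabla Y\|_\infty\leq C\ell^{3/2}$. The product of two normalized harmonics thus varies by at most
$C\ell^2s$ on each disc, and
\[
\|T_\ell\widetilde h_A-A\|\leq C\ell^{1/2}\ell^2s\,\|A\|=C\ell^{-1/2}\|A\| .
\]
For large $\ell$, the linear map $A\mapsto T_\ell\widetilde h_A$ has an inverse of norm at most~$2$.
Composing $A\mapsto\widetilde h_A$ with this inverse proves the lemma on $\Sph$.

On $\RP$, we use the even part $\frac12(h_A(x)+h_A(-x))$. The products $YY'$ are even, and passing to
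the quotient divides both $\int h_AYY'$ and the scalar product of $\cH_\ell$ by two.
\end{proof}

\section{Creation of a multiple eigenvalue}\label{sec:step}

This section is devoted to the inductive step, Proposition~\ref{prop:step}. We state it in
Section~\ref{sec:stable}, where we also construct deformations which preserve finitely many
multiplicities. The estimates at high frequency are gathered in Section~\ref{sec:estimates}, and the
proposition is proved in Section~\ref{sec:proofstep}.

Throughout the section, the metric $g$ is fixed. We write $\Delta=\Delta_g$, and integrals over $M$
refer to the area measure of~$g$. Since $\Delta_{wg}=w^{-1}\Delta$ in dimension two,
\begin{equation}\label{eq:conformal}
\ker(-\Delta_{wg}-\lambda)=\ker(-\Delta-\lambda w).
\end{equation}
The operator on the right-hand side is self-adjoint on the fixed space $L^2(M,g)$.

\subsection{Stable eigenvalues and monotone deformations}\label{sec:stable}
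For $h\in C^0(M)$, consider the bilinear form $q_h(u,u')=\int_Mhuu'$. A finite family of distinct
positive eigenvalues, with eigenspaces $V_1,\dots,V_n$, is called \emph{stable} if every $n$-tuple of
symmetric bilinear forms on $V_1,\dots,V_n$ can be written as
\[
\big(q_h|_{V_1},\dots,q_h|_{V_n}\big),\qquad h\in C^\infty(M).
\]
The condition does not change if the area measure is multiplied by a smooth positive function. The
empty family is stable.

\begin{prop}\label{prop:step}
Let $(M,g)$ be $\rho$-round, and let $\mu_1,\dots,\mu_n$ be a stable family of eigenvalues. Fix an
integer $m\geq0$ and $\delta>0$. For every sufficiently large $\ell$, there are $t\in[0,\delta]$ and a
smooth positive function $w$, with $\|w-1\|_{C^m}\leq\delta$, such that
\begin{enumerate}
\item[(i)] the surface $(M,wg)$ is $\rho$-round;
\item[(ii)] $m_{wg}\big(\mu_j/(1+t)\big)=m_g(\mu_j)$ for $1\leq j\leq n$;
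\item[(iii)] $m_{wg}\big(\ell(\ell+1)\big)\geq(1-3\rho)(2\ell+1)$;
\item[(iv)] the $n+1$ eigenvalues in {\rm(ii)} and {\rm(iii)} form a stable family for $wg$.
\end{enumerate}
\end{prop}

We will use twice the usual reduction to a Schur complement, in the following form. No gap in the
spectrum near $\pm\tau$ is required.

\begin{lem}\label{lem:schur}
Let $L$ be a self-adjoint operator with compact resolvent, and let $\tau>0$. Let $\Pi$ be its spectral
projection on $[-\tau,\tau]$, with range $\cZ$. Let $W$ be bounded and self-adjoint, with
$\|W\|<\tau/2$. Then the compression of $L+W$ to $\cZ^\perp$ has an inverse $R(W)$, extended by zero
on $\cZ$, and $\|R(W)\|\leq2/\tau$. Define two elements of $\Sym(\cZ)$ by
\[
Q(W)=\Pi WR(W)W\Pi,\qquad\Sigma(W)=\Pi(L+W)\Pi-Q(W).
\]
They depend analytically on $W$, and $z\mapsto z-R(W)Wz$ is a bijection from $\ker\Sigma(W)$ onto
$\ker(L+W)$. Moreover, if $\|W\|,\|W'\|\leq\omega<\tau/2$, then
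\begin{equation}\label{eq:Q}
\|Q(W)-Q(W')\|\leq\frac{6\omega}{\tau}\|W-W'\| .
\end{equation}
\end{lem}

\begin{proof}
On $\cZ^\perp$, the operator $L$ has an inverse of norm at most $1/\tau$. A Neumann series gives the
existence of $R(W)$, the bound on its norm, and analyticity.

Write $u=z+y$ with $z\in\cZ$ and $y\in\cZ^\perp$. The component in $\cZ^\perp$ of the equation
$(L+W)u=0$ is equivalent to $y=-R(W)Wz$. The component in $\cZ$ then reads $\Sigma(W)z=0$.

Finally, $\|R(W)-R(W')\|\leq4\tau^{-2}\|W-W'\|$ by the resolvent identity. The left-hand side
of~\eqref{eq:Q} is therefore at most $(4\omega/\tau+4\omega^2/\tau^2)\|W-W'\|$, and
$4\omega^2/\tau^2\leq2\omega/\tau$.
\end{proof}

From now on, we work under the assumptions of Proposition~\ref{prop:step}, with $K$ as in
Definition~\ref{def:round}. The objects in the next lemma do not depend on $\ell$, $m$ or~$\delta$.

\begin{lem}\label{lem:family}
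There are a union of discs $K'\supset K$ with $r(K')<\rho$, two functions $\zeta,v\in C^\infty(M)$, and
a finite-dimensional space $\Psi\subset C^\infty(M)$ such that
\begin{enumerate}
\item[(a)] $0\leq\zeta\leq1$, and $\zeta$ has compact support in $S\setminus K$;
\item[(b)] $v\geq0$ on $M$, $v=0$ on $S\setminus K'$, and $v>0$ on the support of $1-\zeta$ in $M$;
\item[(c)] $|\psi|\leq C\|\psi\|_\infty\,v$ on $M$ for all $\psi\in\Psi$.
\end{enumerate}
In addition, there is a real analytic Lipschitz map $\alpha$, from a ball about the origin of
$\R\times C^0(M)$ to $\Psi$, with $\alpha(0,0)=0$ and $\partial_t\alpha(0,0)=0$, for which the following
holds. Set
\[
w(t,h)=1+tv+h+\alpha(t,h),\qquad V_j(t,h)=\ker\Big(-\Delta-\frac{\mu_j}{1+t}\,w(t,h)\Big).
\]
Then, for all $(t,h)$ in this ball,
\begin{enumerate}
\item[(d)] $\dim V_j(t,h)=\dim V_j$ for $1\leq j\leq n$;
\item[(e)] every $n$-tuple of symmetric bilinear forms on the spaces $V_j(t,h)$ is induced by $q_\psi$
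for a unique $\psi\in\Psi$. If the $n$-tuple is induced by $q_{h'}$ with $h'\in C^0(M)$, then
$\|\psi\|_\infty\leq C\|h'\|_\infty$, where $C$ is independent of $(t,h)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first find a quadrature formula with positive weights. Choose an orthonormal basis $(\phi_{j,a})_a$
of each $V_j$. Let $f:M\to\R^d$ be the map whose components are all the products
$\phi_{j,a}\phi_{j,b}$ with $a\leq b$. Stability means that these components are linearly independent.

The vector $\bar f=\int_Mf$ lies in the interior of the convex cone generated by $f(M)$. Otherwise, some
nonzero linear form would be nonnegative on $f(M)$ and nonpositive at $\bar f$. By continuity of $f$ it
would vanish on $f(M)$, which contradicts linear independence. Choose $x_1,\dots,x_d$ such that the
vectors $f(x_\nu)$ form a basis of~$\R^d$. If we subtract a small positive multiple of their sum from
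$\bar f$, we remain in the cone. Hence there are further points $x_{d+1},\dots,x_N$ such that
\begin{equation}\label{eq:positive}
\bar f=\sum_{\nu=1}^Na_\nu f(x_\nu),\qquad a_1,\dots,a_N>0 .
\end{equation}
If $n=0$, we take $d=N=0$.

We next define $K'$, $\zeta$, $v$ and $\Psi$. Let $\widehat K$ be the compact set
$M\setminus(S\setminus K)$. We obtain $K'$ by slightly increasing the radii of the discs of $K$, and by
adding a small disc centered at each $x_\nu$ which lies in $S\setminus K$. This can be done with
$r(K')<\rho$. The closure of $S\setminus K'$ is a compact subset of $S\setminus K$. Its complement $O$
in $M$ is open, and contains $\widehat K$ and all the points~$x_\nu$.

Choose $\chi\in C_c^\infty(O)$ with $\chi\geq0$ and $\chi>0$ on $\widehat K$. Choose then $\zeta$ with
values in $[0,1]$ such that $1-\zeta$ equals $1$ near $\widehat K$ and is supported in $\{\chi>0\}$. Let
$\beta_\nu\in C_c^\infty(O)$ be nonnegative, with integral $1$, and supported near~$x_\nu$. If these
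supports are small enough, the vectors $\int\beta_\nu f$ are close to $f(x_\nu)$, and the first $d$ of
them form a basis. In view of~\eqref{eq:positive}, for small supports and small $a_0>0$ we can adjust
the first $d$ weights so as to obtain a function
\[
v=a_0\chi+\sum_{\nu=1}^Na_\nu'\beta_\nu,\qquad a_1',\dots,a_N'>0,
\]
which satisfies
\begin{equation}\label{eq:dilation}
\int_M(v-1)f=0 .
\end{equation}
Let $\Psi$ be the span of $\beta_1,\dots,\beta_d$. Items (a), (b) and (c) hold, and
$\psi\mapsto\int\psi f$ is a bijection from $\Psi$ onto~$\R^d$.

It remains to construct $\alpha$. For each $j$, apply Lemma~\ref{lem:schur} to $-\Delta-\mu_j$, with
$\tau$ so small that $\cZ=V_j$, and with $W=-\mu_j\eta$ for a small $\eta\in C^0(M)$. This defines an
analytic map $\eta\mapsto\Sigma_j(\eta)\in\Sym(V_j)$. It vanishes at $0$, and its differential at $0$
sends $\eta$ to the operator of the form $-\mu_jq_\eta|_{V_j}$. Consider the equations
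\[
\Sigma_j\Big(\frac{1+tv+h+\psi}{1+t}-1\Big)=0,\qquad1\leq j\leq n,
\]
with unknown $\psi\in\Psi$. They are satisfied at $(t,h,\psi)=(0,0,0)$. At this point, the differential
with respect to $\psi$ is bijective, and the derivative with respect to $t$ vanishes
by~\eqref{eq:dilation}. The analytic implicit function theorem gives a solution $\psi=\alpha(t,h)$ with
$\alpha(0,0)=0$ and $\partial_t\alpha(0,0)=0$. It is Lipschitz on a small ball.

Since $\Sigma_j$ vanishes, Lemma~\ref{lem:schur} provides a bijection from $V_j$ onto $V_j(t,h)$, which
proves~(d). As $(t,h)\to0$, this bijection tends to the inclusion of $V_j$ in $L^2(M)$. Item~(e) holds
at $(0,0)$, so it holds with a uniform constant on a smaller ball.
\end{proof}

Set $w_t=w(t,0)$. By item~(c) and because $\partial_t\alpha(0,0)=0$, we can fix $t_0\in(0,\delta]$ such
that $(t_0,0)$ lies in the interior of the ball of Lemma~\ref{lem:family} and, for all $t\in[0,t_0]$,
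\begin{equation}\label{eq:monotone}
\frac12v\leq\partial_tw_t\leq\frac32v,\qquad1\leq w_t\leq2,\qquad\|w_t-1\|_{C^m}\leq\frac\delta2 .
\end{equation}

\subsection{Estimates at high frequency}\label{sec:estimates}
We now let $\ell$ be large, and set
\[
\lambda=\ell(\ell+1),\qquad\tau=\ell^{-20},\qquad L_t=-\Delta-\lambda w_t .
\]
Until the end of Section~\ref{sec:step}, the constants $C,c>0$ may depend on all the objects fixed
above, including~$t_0$. They depend neither on $\ell$ nor on $t\in[0,t_0]$.

The first lemma selects the value of $t$.

\begin{lem}\label{lem:wegner}
There is $t\in[0,t_0]$, depending on $\ell$, such that the spectral subspace $\cZ$ of $L_t$ for the
interval $[-\tau,\tau]$ satisfies
\begin{equation}\label{eq:wegner}
\forall z\in\cZ,\qquad\int_Mvz^2\leq C\tau\|z\|^2 .
\end{equation}
\end{lem}

\begin{proof}
The operators $L_t$ are self-adjoint, have a fixed domain and compact resolvent, and depend
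analytically on~$t$. By Rellich's theorem~\cite[Theorem~VII.3.9]{Kat}, there are analytic eigenvalue
branches $e_i(t)$ and an orthonormal basis of corresponding analytic eigenfunctions $z_i(t)$.
By~\eqref{eq:monotone},
\[
-e_i'(t)=\lambda\int_M(\partial_tw_t)\,z_i(t)^2\geq\frac\lambda2\int_Mv\,z_i(t)^2\geq0 .
\]
A branch which meets $[-\tau,\tau]$ for some $t\in[0,t_0]$ thus satisfies $e_i(t_0)\leq1$. Since
$L_{t_0}\geq-\Delta-2\lambda$, the min-max principle and~\eqref{eq:weyl} show that there are at most
$C\lambda$ such branches. Each of them decreases by at most $2\tau$ while it lies in $[-\tau,\tau]$.
Therefore
\[
\int_0^{t_0}\Big(\sum_{i\,:\,|e_i(t)|\leq\tau}\int_Mv\,z_i(t)^2\Big)\dd t
\leq\frac2\lambda\cdot2\tau\cdot C\lambda=4C\tau .
\]
For some $t$, the sum in parentheses is at most $4C\tau/t_0$. This sum is the trace of the nonnegative
form $q_v$ on $\cZ$, so it bounds the largest eigenvalue of this form.
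\end{proof}

We fix this value of $t$, write $L=L_t$, and denote by $\Pi$ the orthogonal projection on~$\cZ$.

Functions will be transferred between $M$ and $S$ by multiplication with~$\zeta$. By items~(a) and~(b)
of Lemma~\ref{lem:family}, the support of $\nabla\zeta$ has a compact neighborhood $G$ contained in
$(S\setminus K)\cap\{v>0\}$. In particular $G\subset K'$. The interior elliptic estimate gives, for any
function $u$ which is smooth near~$G$,
\begin{equation}\label{eq:commutator}
\|[\Delta,\zeta]u\|\leq C\big(\|u\|_{L^2(G)}+\|\Delta u\|_{L^2(G)}\big).
\end{equation}
The second lemma shows that every symmetric operator on $\cZ$ is nearly the compression of a
multiplication operator.

\begin{lem}\label{lem:control}
For large $\ell$, there is a linear map $H:\Sym(\cZ)\to C^\infty(M)$ such that $H(B)$ is supported in
$K_\ell\setminus K$, and
\[
\|H(B)\|_\infty\leq C\ell^7\|B\|,\qquad\|H(B)\|_{C^m}\leq C\ell^{7+3m}\|B\|,\qquad
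\|\Pi H(B)\Pi-B\|\leq C\ell^{-2}\|B\| .
\]
\end{lem}

\begin{proof}
Let $z\in\cZ$ be normalized, so that $\|Lz\|\leq\tau$. The function $v$ has a positive lower bound on
$G$ and on the support of $1-\zeta$. Moreover $0\leq w_t-1\leq Cv$ by~\eqref{eq:monotone}. It follows
from~\eqref{eq:wegner} that
\begin{equation}\label{eq:smallz}
\|z\|_{L^2(G)}+\|(1-\zeta)z\|+\|(w_t-1)z\|\leq C\tau^{1/2}=C\ell^{-10}.
\end{equation}
Since $-\Delta z=Lz+\lambda w_tz$, we also have $\|\Delta z\|_{L^2(G)}\leq C\ell^{-8}$.

Regard $\zeta z$ as a function on~$S$. It satisfies
\[
(-\Delta_S-\lambda)(\zeta z)=\zeta Lz+\lambda\zeta(w_t-1)z-[\Delta,\zeta]z .
\]
By~\eqref{eq:commutator} and~\eqref{eq:smallz}, the right-hand side has norm at most $C\ell^{-8}$. The
other eigenvalues of $-\Delta_S$ are at distance at least $2\ell$ from~$\lambda$. Thus, if $Jz$ denotes
the orthogonal projection of $\zeta z$ on $\cH_\ell$,
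\begin{equation}\label{eq:J}
\|\zeta z-Jz\|_{L^2(S)}\leq C\ell^{-9}.
\end{equation}
Together with~\eqref{eq:smallz}, this shows that the linear map $J:\cZ\to\cH_\ell$ satisfies
$\|J^*J-\mathrm{Id}\|\leq C\ell^{-9}$.

For $B\in\Sym(\cZ)$, set $A=JBJ^*$ and $H(B)=\zeta^2h_A$, where $h_A$ is given by
Lemma~\ref{lem:bumps}. The claims on the support and on the norms of $H(B)$ follow from that lemma. For
normalized $z,z'\in\cZ$, we use~\eqref{eq:J} and the bound $\|h_A\|_\infty\leq C\ell^7\|B\|$ to write
\[
\int_MH(B)zz'=\int_Sh_A\,(\zeta z)(\zeta z')
=\langle AJz,Jz'\rangle+\mathrm O(\ell^{-2}\|B\|)
=\langle Bz,z'\rangle+\mathrm O(\ell^{-2}\|B\|).
\]
This is the last estimate of the lemma.
\end{proof}

The third lemma provides the quasimodes.

\begin{lem}\label{lem:quasimodes}
For large $\ell$, there is $L_*\in\Sym(\cZ)$ such that
\[
\dim\ker L_*\geq(1-3\rho)(2\ell+1),\qquad\|\Pi L\Pi-L_*\|\leq C\mathrm e^{-c\ell}.
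\]
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:avoid} to $K'$, and let $Y\in\cY_\ell$ be normalized. On $M$,
\[
L(\zeta Y)=-[\Delta,\zeta]Y-\lambda(w_t-1)\zeta Y .
\]
The last term vanishes outside $K'$, and $G\subset K'$. By~\eqref{eq:commutator} and the equation
$\Delta Y=-\lambda Y$, we get $\|L(\zeta Y)\|\leq C\mathrm e^{-c\ell}$. The spectral theorem then gives
\[
\|(1-\Pi)(\zeta Y)\|\leq C\tau^{-1}\mathrm e^{-c\ell},\qquad\|L\Pi(\zeta Y)\|\leq C\mathrm e^{-c\ell}.
\]
Since $\zeta=1$ on $S\setminus K'$, we also have $\|\zeta Y\|\geq1-C\mathrm e^{-c\ell}$. Hence
$\|\Pi(\zeta Y)\|\geq1/2$ for large~$\ell$.

The space $F=\Pi(\zeta\cY_\ell)$ therefore has the same dimension as $\cY_\ell$, and the orthogonal
projection $\Pi_F$ on $F$ satisfies $\|L\Pi_F\|\leq C\mathrm e^{-c\ell}$. Set
$L_*=(\Pi-\Pi_F)L(\Pi-\Pi_F)$. Its kernel contains~$F$, and
\[
\Pi L\Pi-L_*=\Pi_FL\Pi+(\Pi-\Pi_F)L\Pi_F
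\]
has norm at most $2\|L\Pi_F\|$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:step}}\label{sec:proofstep}
We look for $w$ in the form $w(t,H(B))$, with $B$ in the ball
\[
\mathcal B=\big\{B\in\Sym(\cZ):\ \|B\|\leq\mathrm e^{-\sqrt\ell}\big\}.
\]
For large $\ell$ and $B\in\mathcal B$, the pair $(t,H(B))$ lies in the domain of~$\alpha$, by
Lemma~\ref{lem:control}. We have $-\Delta-\lambda w(t,H(B))=L+W(B)$, where $W(B)$ is the multiplication
operator
\[
W(B)=-\lambda\big(H(B)+\alpha(t,H(B))-\alpha(t,0)\big).
\]
Since $\alpha$ is Lipschitz, for $B,B'\in\mathcal B$,
\begin{equation}\label{eq:W}
\|W(B)-W(B')\|\leq C\ell^9\|B-B'\|,\qquad\|W(B)\|\leq C\ell^9\mathrm e^{-\sqrt\ell}<\frac\tau2 .
\end{equation}
Lemma~\ref{lem:schur} thus applies to $L$ and $W(B)$. We claim that there is $B\in\mathcal B$ such that
\begin{equation}\label{eq:goal}
\Sigma(W(B))=L_* .
\end{equation}

To see this, note first that item~(c) of Lemma~\ref{lem:family} and~\eqref{eq:wegner} imply
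\begin{equation}\label{eq:psi}
\forall\psi\in\Psi,\qquad\|\Pi\psi\Pi\|\leq C\tau\|\psi\|_\infty .
\end{equation}
We apply this to $\psi=\alpha(t,H(B))-\alpha(t,H(B'))$. With Lemma~\ref{lem:control}, we obtain
\[
\big\|B-B'+\lambda^{-1}\Pi\big(W(B)-W(B')\big)\Pi\big\|\leq C(\ell^{-2}+\tau\ell^7)\|B-B'\| .
\]
On the other hand, \eqref{eq:Q} and~\eqref{eq:W} give
\[
\|Q(W(B))-Q(W(B'))\|\leq C\ell^{38}\mathrm e^{-\sqrt\ell}\,\|B-B'\| .
\]
For large $\ell$, the map
\[
\Gamma(B)=B+\lambda^{-1}\big(\Sigma(W(B))-L_*\big)
\]
therefore has Lipschitz constant at most $1/2$ on~$\mathcal B$. Since $\Sigma(0)=\Pi L\Pi$,
Lemma~\ref{lem:quasimodes} gives $\|\Gamma(0)\|\leq C\mathrm e^{-c\ell}\leq\frac12\mathrm e^{-\sqrt\ell}$.
Hence $\Gamma$ is a contraction of $\mathcal B$ into itself, and its fixed point
solves~\eqref{eq:goal}. We fix this $B$, and set $w=w(t,H(B))$ and $W=W(B)$.

All norms on $\Psi$ are equivalent, so that
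$\|w-w_t\|_{C^m}\leq C\ell^{7+3m}\mathrm e^{-\sqrt\ell}$. In view of~\eqref{eq:monotone}, the function
$w$ is positive and satisfies $\|w-1\|_{C^m}\leq\delta$ for large~$\ell$.

The functions $v$ and $H(B)$, and the elements of $\Psi$, all vanish on $S\setminus(K'\cup K_\ell)$.
Thus $w=1$ on this set. Since $r(K')+r(K_\ell)<\rho$ for large $\ell$, item~(i) holds. Item~(ii) follows
from~\eqref{eq:conformal} and item~(d) of Lemma~\ref{lem:family}.

By~\eqref{eq:conformal}, \eqref{eq:goal} and Lemma~\ref{lem:schur}, the map $Uz=z-R(W)Wz$ is a
bijection from $\ker L_*$ onto the eigenspace $V$ of $wg$ for the eigenvalue~$\lambda$. Together with
Lemma~\ref{lem:quasimodes}, this proves item~(iii).

Let us finally prove item~(iv). The $n+1$ eigenvalues are distinct for large~$\ell$. Let
$B'\in\Sym(\ker L_*)$, extended by zero on the orthogonal complement of $\ker L_*$ in~$\cZ$. By
item~(e) of Lemma~\ref{lem:family}, there is $\psi\in\Psi$, depending linearly on $B'$, such that the
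form associated with $h'=H(B')-\psi$ vanishes on each of the $n$ eigenspaces $V_j(t,H(B))$. Moreover,
$\|\psi\|_\infty+\|h'\|_\infty\leq C\ell^7\|B'\|$.

From~\eqref{eq:W}, we have $\|Uz-z\|\leq C\ell^{29}\mathrm e^{-\sqrt\ell}\|z\|$. Using also
Lemma~\ref{lem:control} and~\eqref{eq:psi}, we obtain
\[
\forall z,z'\in\ker L_*,\qquad
\big|q_{h'}(Uz,Uz')-\langle B'z,z'\rangle\big|\leq C\ell^{-2}\|B'\|\,\|z\|\,\|z'\| .
\]
For large $\ell$, the linear map $B'\mapsto q_{h'}|_V$ is therefore injective, and hence bijective by
equality of dimensions. In other words, any symmetric form on $V$ is induced by a smooth function whose
form vanishes on the $n$ other eigenspaces. The forms on these $n$ eigenspaces can themselves be
prescribed, by item~(e). The family is thus stable, and the proposition is proved.\qed

\section{Maximal multiplicities and eigenfunction growth}\label{sec:final}

We first iterate Proposition~\ref{prop:step} to prove Theorem~\ref{th:perturb}. We then construct
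$\rho$-round metrics of nearly minimal area, and deduce Theorem~\ref{th:main} and
Corollary~\ref{cor:sup}.

\subsection{Proof of Theorem~\ref{th:perturb}}
All $C^m$ norms refer to the initial metric~$g$. Choose $m_0$ and $\delta_0\in(0,1/2)$ such that the
given neighborhood contains all smooth $w$ with $\|w-1\|_{C^{m_0}}\leq\delta_0$.

We start from $w^{(0)}=1$, from the empty family of eigenvalues, and from $\ell_0=2$. At step $n\geq1$,
we apply Proposition~\ref{prop:step} to the $\rho$-round metric $w^{(n-1)}g$ and to the stable family
of $n-1$ eigenvalues constructed so far. This gives a $\rho$-round metric $w^{(n)}g$, a stable family
of $n$ eigenvalues, a degree $\ell_n>\ell_{n-1}$ and a number $t_n\geq0$. By choosing $m=m_0+n$ and
$\delta$ small enough, we ensure that
\[
\|w^{(n)}-w^{(n-1)}\|_{C^{m_0+n}}\leq2^{-n}\delta_0,\qquad t_n\leq2^{-n}\ell_{n-1}^{-2}.
\]
The functions $w^{(n)}$ converge in $C^\infty(M)$ to a function $w\geq1/2$ in the given neighborhood.

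Fix $n$. By items~(ii) and~(iii) of the proposition, for every $p\geq n$ the number
\[
\mu_n^{(p)}=\ell_n(\ell_n+1)\prod_{i=n+1}^p(1+t_i)^{-1}
\]
is an eigenvalue of $w^{(p)}g$ of multiplicity at least $d_n:=\lceil(1-3\rho)(2\ell_n+1)\rceil$. As
$p\to\infty$, it converges to a limit $\mu_n$, and
\[
0\leq\ell_n(\ell_n+1)-\mu_n\leq2\ell_n^2\sum_{i>n}t_i\leq2^{1-n}.
\]
The Dirichlet integral is conformally invariant. The min-max principle thus shows that, for all
$k\geq1$, the ratio $\lambda_k(wg)/\lambda_k(w^{(p)}g)$ lies between the minimum and the maximum of
$w^{(p)}/w$. These two numbers tend to $1$ as $p\to\infty$. Every neighborhood of $\mu_n$ therefore
contains at least $d_n$ eigenvalues of $wg$, counted with multiplicity. Since the spectrum is discrete,
$m_{wg}(\mu_n)\geq d_n$.\qed

\subsection{Proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:sup}}
The starting metrics are given by the following lemma.

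\begin{lem}\label{lem:start}
Let $M$ be a closed connected surface and let $\rho\in(0,1/3)$. Every conformal class on $M$ contains a
$\rho$-round metric of area less than $4\pi+\rho$. If $M$ is not orientable, it also carries a
$\rho$-round metric of area less than $2\pi+\rho$.
\end{lem}

\begin{proof}
Let $g_0$ be a metric in the conformal class, and let $\xi$ be an isothermal coordinate which maps an
open subset of $M$ onto the disc $\{|\xi|<3\}$. Choose a smooth function $\chi$ with values in $[0,1]$,
equal to $1$ on $\{|\xi|\leq1\}$ and supported in $\{|\xi|<2\}$. For $b>1$, the metric
\[
g=\chi\,\frac{4b^2\,|\mathrm d\xi|^2}{(1+b^2|\xi|^2)^2}+(1-\chi)\,b^{-2}g_0
\]
is smooth and conformal to~$g_0$. By stereographic projection, $\{|\xi|<1\}$ is isometric to the
complement in $\Sph$ of a closed disc of radius $2\arctan(1/b)$. The rest of $M$ has area
$\mathrm O(b^{-2})$. The first claim follows by taking $b$ large.

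A non-orientable closed surface is the connected sum of $\RP$ with a closed surface. It therefore
contains a copy of the complement in $\RP$ of a closed disc of radius $\rho/4$. Let $K$ be the
concentric closed disc of radius $\rho/2$. Choose a cutoff function $\chi$ with compact support in this
copy and equal to $1$ on $\RP\setminus K$. If $g_S$ is the round metric and $g_0$ is any metric on $M$,
then $g=\chi g_S+(1-\chi)b^{-2}g_0$ is $\rho$-round. As $b\to\infty$, its area tends to
$\int_S\chi\leq2\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $a=4\pi$ in case~(i), and $a=2\pi$ in case~(ii). Apply Theorem~\ref{th:perturb} to the corresponding
metric $g$ of Lemma~\ref{lem:start}, with $w$ so close to $1$ that $\Area(M,wg)<a+\rho$. Choose $k_n$
such that $\lambda_{k_n}(wg)=\mu_n$. By~\eqref{eq:weyl}, $k_n\sim\Area(M,wg)\,\ell_n^2/(4\pi)$. Hence
\[
\mathfrak m(wg)\geq\lim_{n\to\infty}\frac{(1-3\rho)(2\ell_n+1)}{\sqrt{k_n}}
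\geq2(1-3\rho)\Big(\frac{4\pi}{a+\rho}\Big)^{1/2}.
\]
As $\rho\to0$, the right-hand side tends to $2$ in case~(i) and to $2\sqrt2$ in case~(ii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sup}]
When the area is $4\pi$, we have $\lambda_k\sim k$. There are thus eigenvalues $\mu_n\to\infty$ with
$\liminf m_g(\mu_n)/\sqrt{\mu_n}\geq2-\eps$. The mean value of $E_{\mu_n}$ is $m_g(\mu_n)/(4\pi)$. Let
$x_n$ be a maximum point of $E_{\mu_n}$, and let $(\phi_a)$ be an orthonormal basis of the eigenspace.
The normalized eigenfunction
\[
u_n=E_{\mu_n}(x_n)^{-1/2}\sum_a\phi_a(x_n)\,\phi_a
\]
satisfies $u_n(x_n)^2=E_{\mu_n}(x_n)\geq m_g(\mu_n)/(4\pi)$. This proves~\eqref{eq:sup}.

For the last claim, let $X_n=\{x\in M:\ E_{\mu_n}(x)\geq\sqrt{\mu_n}/(8\pi)\}$. For large $n$, we have
$m_g(\mu_n)\geq\sqrt{\mu_n}$, and~\eqref{eq:hormander} gives
\[
\sqrt{\mu_n}\leq\int_ME_{\mu_n}\leq C_g\sqrt{\mu_n}\,\Area(X_n)+\frac12\sqrt{\mu_n}.
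\]
Thus $\Area(X_n)\geq1/(2C_g)$. The set of points which belong to infinitely many $X_n$ therefore has
area at least $1/(2C_g)$.
\end{proof}

\end{document}
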